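\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\tilde{O}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\pred}{pred}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\price}{price}
\DeclareMathOperator*{\avg}{avg}

\title{Linear Size Hypergraph Cut Sparsifiers in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A cut sparsifier of a weighted hypergraph is a reweighted subhypergraph in which every cut keeps its weight up to a factor $1\pm\eps$. Chen, Khanna and Nagda (2020) showed that $O(n\log n/\eps^2)$ hyperedges suffice on $n$ vertices, and Quanrud (2024) achieved this size in near-linear time. For graphs, the optimal size $O(n/\eps^2)$ can be reached quickly by spectral methods.

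We give an almost-linear time algorithm that reaches the optimal size for hypergraphs of arbitrary rank. If $p$ is the sum of the hyperedge sizes, then for any $\gamma\in(0,1]$ it finds a sparsifier with $O(n/(\gamma\eps^2))$ hyperedges in $\tO(p+n^{1+\gamma}/\eps^2)$ time. The sparsifier also preserves all multiway cuts. The algorithm and its analysis are combinatorial.
\end{abstract}

\section{Introduction}

Cut sparsification replaces a large network by a small one on which cut problems have nearly the same answers. Its usefulness depends both on the size of the result and on the time needed to find it. Bencz\'ur and Karger~\cite{BK} found graph sparsifiers with $O(n\log n/\eps^2)$ edges in near-linear time. Batson, Spielman and Srivastava~\cite{BSS} reduced the size to $O(n/\eps^2)$, and later work attained this size in almost-linear time~\cite{LS15} and then in near-linear time for fixed $\eps$~\cite{LS17,JRT}.

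In a hypergraph, an edge is an arbitrary set of vertices, and it is cut when it meets both sides. Following~\cite{KK,CX}, Chen, Khanna and Nagda~\cite{CKN} constructed hypergraph sparsifiers of size $O(n\log n/\eps^2)$ in $\tO(mn+n^{10}/\eps^7)$ time, where $m$ is the number of edges. Quanrud~\cite{Q} obtained the same size, for multiway cuts as well, in time near-linear in the input size $p=n+\sum_e|e|$. These algorithms sample edges at random, which costs a factor $\log n$ even on graphs. We remove that factor and keep the running time almost linear.

\begin{theorem}\label{thm:main}
Given a weighted hypergraph $H$ and parameters $0<\eps<1$ and $0<\gamma\le1$, a randomized algorithm constructs, with high probability, a $(1\pm\eps)$-approximate cut sparsifier of $H$ of size $O\big(\frac{n}{\gamma\eps^2}\big)$ in $\tO(p+n^{1+\gamma}/\eps^2)$ time. The sparsifier preserves all multiway cuts. The implied constants do not depend on $\gamma$, on the rank, or on the weights.
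\end{theorem}

For fixed $\gamma$ the size is optimal, since some graphs need $\Omega(n/\eps^2)$ edges when $\eps\ge n^{-1/2}$~\cite{ACK}. We may assume $m\ge n/\eps^2$, as otherwise $H$ itself is small enough. Taking $\gamma$ to be a constant, or $\ln\ln n/\ln n$, gives the following.

\begin{corollary}
Fix $c>0$. A sparsifier of size $O(n/\eps^2)$ can be found in $\tO(mn)$ time, in $O(p^{1+c})$ time, and, whenever $p\ge n^{1+c}/\eps^2$, in $\tO(p)$ time. For every input, a sparsifier of size $O\big(\frac{n\log n}{\eps^2\log\log n}\big)$ can be found in $\tO(p)$ time.
\end{corollary}

Theorem~\ref{thm:main} falls short of size $O(n/\eps^2)$ in $\tO(p)$ time on \emph{every} input. We do not know whether that is possible. Example~\ref{ex:two} shows where our method stops.

The algorithm repeatedly deletes some edges and doubles the weight of others. Each such round has three technical steps. First, we encode every cut as a short program of local relabeling operations. Second, we group the instructions of a program into clusters, at several scales. This writes the cut as a sum of vectors, each with a description length that does not pay $\log n$ for its location. Third, we choose the edges to delete at random, while monitoring the vectors of description length at most $\gamma\ln n$. There are at most $n^{1+\gamma}$ of these per encoding, and a union bound handles all the others.

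\smallskip\noindent{\bf Related Work:}
Spectral hypergraph sparsifiers of near-linear size were obtained in~\cite{KKTY,Lee,JLS}, and Liu and Zhang~\cite{LZ} reached $O(n\log n/\eps^2)$. We make no claim about spectral sparsification. Recently Reis and Rothvoss~\cite{RR26} proved the bound $O(n/\eps^2)$ for $\ell_1$ sparsifiers, and Basu, Kothari, Meka and Tudose~\cite{BKMT} proved it for binary linear codes. Their volume arguments lead to exponential-time algorithms, and we do not use them. The trade-off in Theorem~\ref{thm:main} has the same shape as that of Lee and Sun~\cite{LS15} for graphs.

Several of our tools are borrowed. Sparsification by repeated partial coloring follows~\cite{RR20}. Freezing variables near a dangerous event is due to Beck~\cite{Beck}, and thresholds that vary with the constraint are standard in partial coloring~\cite{LM}. Bilu and Linial~\cite{BL} controlled graph signings through connected sets. Monitoring only the likely bad events is an idea of Haeupler, Saha and Srinivasan~\cite{HSS}. Claim~\ref{cl:kraft} adapts the percolation bound on the number of lattice animals~\cite{Kes}, and Claim~\ref{cl:conc} uses the sampling argument of Karger, Klein and Tarjan~\cite{KKT}. Lemma~\ref{lem:forest} uses iterated region growing~\cite{Awe,AKPW}, and Lemma~\ref{lem:sample} uses forest decompositions as in~\cite{NI,FHHP}.

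\medskip\noindent{\bf Organization:}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:overview} defines our encodings, called frames, and reduces Theorem~\ref{thm:main} to two statements about them. Section~\ref{sec:frame} builds one frame, and Section~\ref{sec:sign} uses frames to sparsify. Section~\ref{sec:weights} handles weights and builds the required family of frames in near-linear time.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $H=(V,E,w)$ have $n$ vertices and $m$ edges of positive weight. After merging parallel edges, $m\le2^n$. A partition \emph{cuts} a set if the set meets two or more parts. A labeling cuts a set if it is not constant on it. We write $\delta(\cP)$ for the edges cut by a partition $\cP$ of $V$. Our sparsifiers are reweighted subhypergraphs that preserve $w(\delta(\cP))$ within a factor $1\pm\eps$ for every $\cP$.

The notation $\tO$ hides powers of $\log p$. Arithmetic operations and logarithms take unit time. ``With high probability'' means with probability $1-n^{-c}$ for any prescribed constant $c$.

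Put $K=m/n$. From Section~\ref{sec:constr} on, $K$ exceeds a large constant. Let $L=2^J$ be the least power of two that is at least $3\log_2m$, so $L=O(n)$. The \emph{class} of an edge is $i(e)=\lfloor\log_2w_e\rfloor$, and $E_i$ is the set of edges of class $i$. Sums over classes range over nonempty classes. Class $i$ is \emph{negligible} for $\cP$ if $\cP$ cuts an edge of class at least $i+L$. The negligible classes have total weight at most $2w(\delta(\cP))/m^2$.

\subsection{Concentration Bounds}

\begin{lemma}[Chernoff; Azuma--Hoeffding]\label{lem:tail}
(a) If $X$ is a sum of independent $[0,1]$-valued variables, then $\Ex e^X\le e^{2\Ex X}$ and $\Pr[X\le\Ex X/2]\le e^{-\Ex X/8}$.
(b) If a martingale starts at $0$ and its $i$th increment is at most $2|v_i|$ in absolute value, where $v\ne0$, then its absolute value ever reaches $a\|v\|_2$ with probability at most $2e^{-a^2/8}$.
\end{lemma}

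\section{Construction of Linear Size Hypergraph Cut Sparsifiers}\label{sec:overview}

\subsection{Overview of Our Approach}

A round chooses signs $s_e\in\{-1,0,1\}$ and replaces $w_e$ by $(1+s_e)w_e$. We want many signs to be $-1$ and every cut to change by a fraction $O(1/\sqrt K)$. Two informal examples show what must be monitored.

\begin{example}
Take a $2K$-regular graph with $K$ constant. Under independent signs, many vertices lose all their edges. The remedy is to watch each vertex and stop signing its edges once they become unbalanced. This leaves only a small fraction of the edges unsigned.
\end{example}

\begin{example}\label{ex:two}
Take many disjoint copies of a hypergraph with $M$ vertices and $KM$ edges, where $KM$ is a small multiple of $\log n$. Under independent signs, every sign pattern occurs in some copy. So we also watch cuts involving about $(\log n)/K$ vertices, and we do this by enumeration. This is the source of the factor $n^\gamma$.
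\end{example}

To see which vectors to watch, think of a rooted spanning tree that contains about a $1/K$ fraction of a given cut. The cut is produced by flipping the labels in the subtree below each cut tree edge. Flips that affect disjoint sets of edges contribute additively. Flips that affect many common edges are cheap to describe together, because one can be found from the other through a random edge. A frame abstracts this picture. Its operations are more general than subtree flips, in order to cope with large edges and with weights.

\subsection{Construction of the Cut Sparsifier}\label{sec:constr}

\begin{definition}
A \emph{frame} consists of the following.
\begin{itemize}
\item A ground set $W$, partitioned into \emph{blocks} of size at most $2L$.
\item A set of \emph{covered} edges of $H$. Each has an \emph{image} $\hat e\subseteq W$, possibly empty, with which we identify it.
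\item A sequence of at most $37n$ \emph{gates}. A gate $X$ has a \emph{region} $\reg(X)\subseteq W$, an integer \emph{level} $1\le\ell(X)\le8L$, and a finite set of \emph{moves} with a probability distribution $\pi$. Levels do not increase along the sequence.
\end{itemize}
We require:
\begin{enumerate}
\item[(F1)] $\reg(X)$ meets at most $2^{\ell(X)}$ blocks and at most $K2^{\ell(X)}$ covered edges.
\item[(F2)] Each block and each covered edge meets the regions of at most $2^k$ gates of level at most $k$.
\item[(F3)] A move of $X$ adds to a labeling $W\to\F_2$ a function supported on $\reg(X)$. This function depends only on the differences of labels within blocks that meet $\reg(X)$. A move can be sampled and applied, and its probability computed, in $\tO(|\reg(X)|)$ time.
\end{enumerate}
\end{definition}

A \emph{program} $D$ selects some gates and one move at each. Its \emph{output} is obtained by applying these moves in order to the zero labeling. Its cost is
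\[
\cost(D)=\sum_{a\in D}\big(\ell(a)+\ln(1/\pi(a))\big),
\]
where a move has the level of its gate.

For a partition $\cP$ of $W$, let $\price(\cP)$ be the least $\psi$ with two properties. First, $\cP$ cuts at most $\psi$ blocks. Second, there is one set of gates such that, for every labeling $\phi:W\to\F_2$ constant on the parts of $\cP$, some program with exactly these gates and cost at most $\psi$ \emph{realizes} $\phi$. This means that its output differs from $\phi$ by a constant on each block and on each covered edge.

\begin{definition}
A family of $T$ frames is \emph{thin} if each covers at least $0.94m$ edges and the following holds for every partition $\cP$ of $V$. For each frame $t$ and each non-negligible class $i$, the ground set has a partition $\cP_{t,i}$ that cuts exactly those covered edges that lie in $\delta(\cP)\cap E_i$, and
\[
\frac1T\sum_t\sum_i2^i\price(\cP_{t,i})=O\big(w(\delta(\cP))/K\big).
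\]
\end{definition}

\begin{theorem}\label{thm:thin}
A thin family of $L^{O(1)}$ frames can be found in $\tO(p)$ time with high probability.
\end{theorem}

\begin{theorem}\label{thm:sign}
Given such a family and $0<\gamma\le1$, in $\tO(p+mn^{3\gamma})$ time we can find, with high probability, a vector $s\in\{-1,0,1\}^E$ with at least $2m/5$ entries equal to $-1$ such that, for every partition $\cP$ of $V$,
\[
\Big|\sum_{e\in\delta(\cP)}s_ew_e\Big|\le\frac{C}{\sqrt{\gamma K}}\,w(\delta(\cP)).
\]
Here $C$ is an absolute constant.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A \emph{phase} with parameter $\gamma'$ repeats the following while $m>C'n/(\gamma'\eps^2)$, for a large constant $C'$. Apply Theorems~\ref{thm:thin} and~\ref{thm:sign}, replace $w_e$ by $(1+s_e)w_e$, and delete the edges of weight zero. Each round leaves at most $3/5$ of the edges. So there are $O(\log m)$ rounds, and their error bounds are dominated by a geometric series with sum $O(C\eps/\sqrt{C'})\le\eps/4$.

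Run one phase with $\gamma'=1/\ln n$. It takes $\tO(p)$ time and leaves $O(n\log n/\eps^2)$ edges. Then run one with $\gamma'=\gamma/3$. It takes $\tO(p+n^{1+\gamma}/\eps^2)$ time and leaves $O(n/(\gamma\eps^2))$ edges. The relative errors sum to at most $\eps/2$, so every cut is preserved within $1\pm\eps$.
\end{proof}

\section{Finding a Frame}\label{sec:frame}

In this section the vertices are points on a line and the edges are unweighted. Section~\ref{sec:weights} reduces the general case to this one.

Let $W_0\subseteq[0,17n)$ be a set of points at mutual distance at least $1/L$. A \emph{gap} $g$ is a pair of consecutive points, and $|g|$ is their distance. We are given at most $m$ edges, which are subsets of $W_0$. A sub-multiset $A$ of them is \emph{available}.

\begin{lemma}\label{lem:line}
In time $\tO(n+m+\sum_e|e|)$ we can construct a frame with $W\supseteq W_0$, and nonnegative \emph{charges} $y$ on the gaps and the available edges, such that:
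\begin{enumerate}
\item[(a)] every partition of $W_0$ extends to a partition of $W$ whose price is at most the total charge of the gaps and available edges that it cuts;
\item[(b)] $\sum_{e\in A}y(e)+\sum_gy(g)|g|^4=O(n)$, and every charge is $O(L^5)$;
\item[(c)] all but $|A|/1000+20n$ available edges are covered;
\item[(d)] given $W_0$, a string of $O(nL^2)$ bits determines which subsets of $W_0$ are covered when they occur as edges.
\end{enumerate}
\end{lemma}

We need a forest in which most subtrees are small. The next lemma is proved in Appendix~\ref{app:forest}. We call the edges of a forest \emph{arcs}.

\begin{lemma}\label{lem:forest}
Given a hypergraph with at most $N$ nodes and edge multiset $A$, we can find in near-linear time a rooted forest on the nodes with the following properties. Each arc lies inside an edge of $A$, its \emph{owner}, and no edge owns more than $L$ arcs. All but $|A|/1000+N$ edges lie inside a tree. For any nonnegative node masses of total $O(N)$, the subtree masses $M(x)$ satisfy $\sum_x\min(L,\sqrt{M(x)})=O(N)$.
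\end{lemma}

\subsection{The Algorithm}

For $0\le d\le J$, a \emph{$d$-interval} is an interval $[h2^{-d},(h+1)2^{-d})$ with $h$ an integer. A $J$-interval contains at most one point. Give each point $v\in W_0$ a \emph{shadow}, a new element at the same position that lies in no edge. Let $W$ consist of the points and their shadows. The blocks are the nonempty intersections of $W$ with $0$-intervals.

\paragraph{Step 1: a forest of blocks.}
Apply Lemma~\ref{lem:forest} with $N=17n$. The nodes are the blocks, and each available edge is replaced by the set of blocks it meets.

\paragraph{Step 2: groups.}
Initially all points are ungrouped. For $d=J,J-1,\dots,1$, call the ungrouped points of a $d$-interval a \emph{$d$-cell}, and scan the available edges that lie inside one tree and do not yet own a group. If such an edge meets at least $16^d$ $d$-cells, the union of $16^d$ of them becomes a \emph{group of depth $d$}, owned by that edge. Finally, each remaining nonempty $0$-cell becomes a group of depth $0$. There are at most $17n8^{-d}$ groups of depth $d$.

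Declare an edge \emph{covered} if it lies inside one tree and, for each $d\ge1$, its points of depth less than $d$ occupy fewer than $16^d$ $d$-intervals. A scanned edge that owns no group is covered. For $d<J$, a covered edge meets fewer than $16^{d+1}$ groups of depth $d$, since these occupy distinct $(d+1)$-intervals.

The shadows in a block also form a group, called a \emph{shadow group}. Its owner is the owner of the arc to the parent block, if there is one.

\paragraph{Step 3: gates.}
The gates are the groups. We give them \emph{anchors}. A group of points is anchored at the shadow of one of its own points. The shadow group of a non-root block is anchored at the shadow of a point that lies both in its owner and in the parent block. The shadow group of a root block has no anchor. The \emph{parent} of a group is the group containing its anchor. Define recursively
\[
\sub(v)=\{v\}\cup\bigcup_{Y\text{ anchored at }v}\reg(Y),\qquad\reg(X)=\bigcup_{v\in X}\sub(v).
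\]
A shadow group has mass $1$, and a group of depth $J$ has mass $L^2$. A group $X$ of depth $d<J$ has mass $4^d+(\deg X/K)^{1/4}$, where $\deg X$ counts the covered edges meeting $X$. Let $M(X)$ be the total mass of the groups in $\reg(X)$, and put
\[
\ell(X)=8\big\lceil\min\big(L,\sqrt{M(X)}\big)\big\rceil .
\]
Order the groups by non-increasing level, with parents before children. Order $W$ by groups, and arbitrarily within each group.

\paragraph{Step 4: moves.}
If $v$ is the first element of its block, put $\pred(v)=v$ and $\beta_v=1/2$. Otherwise let $d(v)\le J$ be the largest $d$ for which the $d$-interval of $v$ contains an earlier element. Let $\pred(v)$ be such an element, and put $\beta_v=4^{-d(v)-1}$. A $d$-interval contains at most one $v$ with $d(v)=d$, so $\sum_v\beta_v=O(n)$.

A move of $X$ is a subset $F\subseteq X$. Under $\pi$, each $v$ belongs to $F$ independently with probability $\beta_v$. The move goes through $v\in X$ in order and adds
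\[
\one[v\in F]+\phi(v)+\phi(\pred(v))
\]
to every label in $\sub(v)$, where $\phi$ is the current labeling. Property (F3) is immediate, and
\begin{equation}\label{eq:move}
\ln(1/\pi(F))\le2\sum_{v\in X}\beta_v+\sum_{v\in F,\ \pred(v)\ne v}2(d(v)+1).
\end{equation}

\begin{claim}\label{cl:levels}
Properties (F1) and (F2) hold, and $\sum_X\ell(X)=O(n)$.
\end{claim}
\begin{proof}
There are at most $17n(8/7+1)\le37n$ gates. The degrees of the groups of depth $d<J$ sum to at most $16^{d+1}m$. By H\"older's inequality, their masses sum to at most
\[
17n2^{-d}+(17n8^{-d})^{3/4}(16^{d+1}n)^{1/4}=O(n2^{-d}).
\]
The groups of depth $J$ have total mass at most $17n2^{-J}$. So the total mass is $O(n)$. A group of points has no children, so its level is at most a constant times its mass. For the shadow groups use Lemma~\ref{lem:forest}, giving each block the mass of its shadow group and of the groups of points anchored there. This proves $\sum_X\ell(X)=O(n)$.

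At level $8L$ both properties are trivial, since $2^{8L}\ge m^{24}$. Let $1\le u<L$ be an integer. A gate of level at most $8u$ has $M(X)\le u^2$, so its region contains no group of depth $J$. Any other group, of mass $\mu$, meets at most $\mu^2$ blocks and at most $K\mu^4$ covered edges. As $u^8\le2^{8u}$, (F1) follows.

A group of points with mass at most $u^2$ has depth $d$ with $2^d\le u$. Hence a covered edge meets at most $\sum_{2^d\le u}16^{d+1}\le18u^4$ groups of mass at most $u^2$, and a block meets at most $1+2u$. Each group lies in at most $u^2$ regions with $M(X)\le u^2$, because $M$ grows by at least $1$ from child to parent. As $18u^6\le2^{8u}$, (F2) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
The \emph{intervals of a group} are the $d$-intervals of its cells, or the $0$-interval of its block if it is a shadow group. Put $\kappa(X)=\ell(X)+2\sum_{v\in X}\beta_v$. Charge $\kappa(X)$ to the owner of $X$ and to every gap inside an interval of $X$. In addition, for every $d$-interval, charge $2(d+1)$ to every gap inside it.

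(a) Extend $\cP$ by putting each shadow in the part of its point. Every cut block contains a cut gap, of charge at least $2$. Call $X$ \emph{needed} if $\cP$ cuts the set formed by $X$ and its anchor. The owner of a group of points meets all its cells. The owner of a shadow group meets its block and contains the point whose shadow is the anchor. A group with no owner has one interval, which contains its anchor if it has one. So if $X$ is needed, then $\cP$ cuts its owner or a gap inside one of its intervals.

Let $\phi$ be constant on the parts of $\cP$. Blocks and covered edges lie inside trees. We may therefore add a constant to $\phi$ on each tree so that it vanishes at some point of each root block. We build a program on the needed gates with output $\phi$. The invariant is that after the turn of $X$, the labels on $X$ and on all earlier groups agree with $\phi$.

Just before that turn, all of $X$ carries the label of its anchor, or $0$ if there is none. Indeed, for $v$ in an earlier group, $\sub(v)$ contains $X$ if it contains the anchor and misses $X$ otherwise. If $X$ is not needed, its labels are thus already correct. If $X$ is needed, choose $F$ as follows. When $\pred(v)\ne v$, include $v$ exactly if $\phi(v)\ne\phi(\pred(v))$. When $\pred(v)=v$, include $v$ exactly if its current label is wrong. This corrects each $v$ in turn, and $\sub(v)$ contains no earlier element.

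By~\eqref{eq:move}, the cost is at most $\sum_{X\text{ needed}}\kappa(X)$ plus $2(d(v)+1)$ for each cut pair $\{v,\pred(v)\}$. Such a pair forces a cut gap in the $d(v)$-interval of $v$, and that interval has only one such $v$. So the charges pay for the cost.

(b) Claim~\ref{cl:levels} gives $\sum_X\kappa(X)=O(n)$. The gaps inside a $d$-interval satisfy $\sum|g|^4\le16^{-d}$, and a group of depth $d$ has $16^d$ intervals. So the sum in (b) is at most $2\sum_X\kappa(X)+\sum_d17n2^d\cdot2(d+1)16^{-d}=O(n)$. A group has $O(L^4)$ elements, so $\kappa(X)=O(L^4)$. An edge owns at most $L+1$ groups, and a gap lies in intervals of at most $J+2$ groups. Hence every charge is $O(L^5)$.

(c) Step 1 loses at most $|A|/1000+17n$ available edges, and at most $17n/7$ edges own a group of points.

(d) It suffices to record the partition of the blocks into trees and the depth of each of the at most $17nL$ points.

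Step 2 makes $J$ passes over the edges, and the other steps also take near-linear time.
\end{proof}

\section{Constructing a Cut Sparsifier from a Thin Family}\label{sec:sign}

This section proves Theorem~\ref{thm:sign}. Given a frame, draw independent uniform numbers $u_e\in[0,1]$ for its covered edges. Let $\Pi_t$ consist of all blocks and all covered edges with $u_e\le8^t/K$. The frame together with these nested sets is a \emph{view}. For each frame we draw $\tau=\lceil C_0\ln n\rceil$ independent views, where $C_0$ is a large constant.

Let $j^*=\lceil\log_2K\rceil$. For $0\le j\le j^*$, a \emph{$j$-program} $D$ selects some gates and, at each, an \emph{instruction}, which is a $(j+1)$-tuple of moves. Instructions act coordinatewise on labelings $W\to\F_2^{j+1}$. Cost is defined as before, with $\pi$ the product distribution. Let $x(D)$ be the indicator vector of the covered edges cut by the output, and let $b(D)$ be the number of blocks it cuts.

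\subsection{Clusters}

Fix a view and a $j$-program $D$. Below, $f$ is a block or a covered edge. An instruction $a$ \emph{touches} $f$ if its region meets $f$. It \emph{watches} $f$ if in addition $f\in\Pi_{j+\ell(a)}$.

Let $a'$ and $a$ be consecutive, in this order, among the instructions touching $f$. They form a \emph{link at $f$} if the labeling just before $a$ cuts $f$. The link has level $\ell(a)$, and it is \emph{visible} if $a$ watches $f$. The \emph{clusters} of $D$ are the connected components of the graph of visible links. A program with exactly one cluster is \emph{connected}.

Let $U_a$ be the function added by $a$ when $D$ is run, and put $U(D')=\sum_{a\in D'}U_a$.

\begin{claim}\label{cl:runs}
Let $D_0$ be a prefix of $D$ in which no link at $f$ joins different clusters of $D$. Let $D'$ be a union of clusters. If $D'$ contains the last instruction of $D_0$ touching $f$, then $U(D'\cap D_0)-U(D_0)$ is constant on $f$. Otherwise $U(D'\cap D_0)$ is constant on $f$.
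\end{claim}
\begin{proof}
Split the instructions of $D_0$ touching $f$ into maximal runs joined by links at $f$. Each run lies in one cluster. The labeling is constant on $f$ before each run. So every run except the last sums to a constant on $f$.
\end{proof}

The hypothesis holds whenever $f\in\Pi_{j+k}$ and all instructions in $D_0$ have level at least $k$.

\begin{claim}\label{cl:local}
If a union $D'$ of clusters is run on its own, its instructions add the same functions $U_a$ and have the same visible links as in $D$.
\end{claim}
\begin{proof}
Induct on $a\in D'$. Let $D_0$ be the prefix before $a$, and let $a$ watch $f$. Claim~\ref{cl:runs} applies. If $U(D_0)$ cuts $f$, then the last instruction of $D_0$ touching $f$ is visibly linked to $a$, and so lies in $D'$. Whether or not $U(D_0)$ cuts $f$, it follows that $U(D'\cap D_0)-U(D_0)$ is constant on $f$. Thus $a$ has the same visible links to earlier instructions. Since $a$ watches every block that it touches, (F3) shows that it adds the same function.
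\end{proof}

In particular, every cluster is a connected program, and the outputs of the clusters sum to the output of $D$.

For a connected $j$-program $Q$, let $\Gamma_k(Q)$ be the set of $f\in\Pi_{j+k}$ that are cut by the output of $Q$ or touched by an instruction of $Q$ of level at most $k$. The \emph{description length} of $Q$ is
\[
\lambda(Q)=6(j+1)\cost(Q)+2\sum_{k=1}^{8L}32^{-(j+k)}|\Gamma_k(Q)|.
\]
A \emph{random $j$-program} selects each gate $X$ independently with probability $64^{-(j+\ell(X))}$ and draws its instruction from $\pi$.

\begin{claim}\label{cl:kraft}
A connected $j$-program $Q$ is a cluster of a random $j$-program with probability at least $e^{-\lambda(Q)}$. This remains true if some gates not used by $Q$ are never selected. Consequently $\sum_j\sum_Qe^{-\lambda(Q)}\le n$.
\end{claim}
\begin{proof}
Say that a gate of level $k$ \emph{interferes} if its region meets a member of $\Gamma_k(Q)$. We show that $Q$ is a cluster of any $D\supseteq Q$ whose other gates do not interfere. By Claim~\ref{cl:local}, it suffices to exclude visible links with exactly one end in $Q$.

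Suppose that $(a',a)$ is such a link, at $f$, with $a$ as early as possible. Put $k=\ell(a)$, so that $f\in\Pi_{j+k}$ and $\ell(a')\ge k$. If $a\in Q$, then $f\in\Gamma_{\ell(a')}(Q)$, so the gate of $a'$ interferes.

Now let $a'\in Q$, and let $D_0$ be the prefix before $a$. Then $Q\cap D_0$ is a union of clusters of the program $D_0$. By Claims~\ref{cl:runs} and~\ref{cl:local}, its output cuts $f$. The remaining instructions of $Q$ have level at most $k$. Either one of them touches $f$, or the output of $Q$ cuts $f$. So $f\in\Gamma_k(Q)$ and the gate of $a$ interferes. Both cases are contradictions.

By (F2), at most $2^k|\Gamma_k(Q)|$ gates of level $k$ interfere. Using $1-z\ge e^{-2z}$ for $z\le1/2$, the probability that $Q$ is a cluster is at least
\[
\prod_{a\in Q}64^{-(j+\ell(a))}\pi(a)\cdot\prod_k\exp\big(-2\cdot64^{-(j+k)}2^k|\Gamma_k(Q)|\big)\ge e^{-\lambda(Q)}.
\]
The expected number of clusters is at most $37n\cdot64^{-j-1}$. Summing over $j$ gives the last assertion.
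\end{proof}

Let $h_e(D)$ be the number of clusters of $D$ whose output cuts $e$. If $h_e(D)\le1$, then $h_e(D)=x(D)_e$. We measure the remaining overlap by
\[
Y(D)=\sum_{e:\,h_e(D)\ge2}h_e(D)^2.
\]

\begin{claim}\label{cl:conc}
With high probability, the following holds for every frame, every $j\le j^*$ and every $j$-program $D$, where averages are over the $\tau$ views of the frame:
\begin{align*}
\avg Y(D)&=O\big(8^{-j}K\cost(D)\big),\\
\avg\sum_{Q\text{ cluster of }D}\lambda(Q)&=O\big((j+1)\cost(D)+b(D)+\|x(D)\|_1/K\big).
\end{align*}
\end{claim}
\begin{proof}
Fix $D\neq\emptyset$ and consider one random view. The links of $D$ do not depend on the view; only their visibility does.

\emph{Overlap.} Let $Z_k$ count the edges with a link of level at least $k$ between different clusters. If $e$ has no link between different clusters, then $h_e\le1$ by Claim~\ref{cl:runs}. Otherwise let $k$ be the largest level of such a link. Apply Claim~\ref{cl:runs} to the prefix of levels above $k$, and (F2) to the remaining instructions, to get $h_e\le1+2^k$. Hence $Y(D)\le\sum_{k\ge1}4^{k+1}Z_k$.

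Put $\rho_k=8^{j+k}/K$. If $\rho_k\ge1$, then $Z_k=0$. Otherwise reveal, edge by edge, whether $e\in\Pi_{j+k}$. Maintain the graph on $D$ formed by the links of level at least $k$ at the edges found in $\Pi_{j+k}$. All these links are visible. Call $e$ \emph{useful} if, at its turn, it has a link of level at least $k$ between two components of this graph. A useful edge lies in $\Pi_{j+k}$ with probability $\rho_k$, and this can happen fewer than $|D|$ times. Every edge counted by $Z_k$ is useful and lies outside $\Pi_{j+k}$. So $\rho_kZ_k$ is stochastically dominated by a sum of $|D|$ independent exponential variables of mean $1$, and $\Ex e^{\rho_kZ_k/2}\le2^{|D|}$. Since $8^{j-1}Y(D)/K\le\sum_k2^{-k}\rho_kZ_k/2$, convexity gives
\begin{equation}\label{eq:Y}
\Ex\exp\big(8^{j-1}Y(D)/K\big)\le2^{|D|}.
\end{equation}

\emph{Description length.} Let $r_k(f)\le2^k$ count the instructions of level at most $k$ touching $f$. For $f\in\Pi_{j+k}$, the number of clusters $Q$ with $f\in\Gamma_k(Q)$ is at most
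\[
2r_k(f)+\one[\text{the output of $D$ cuts $f$}].
\]
Indeed, at most $r_k(f)$ clusters contain such an instruction. By Claim~\ref{cl:runs}, applied to the prefix of levels above $k$, at most one other cluster cuts $f$. If $r_k(f)=0$, that cluster exists only when the output of $D$ cuts $f$.

By (F1), the blocks contribute $O(b(D)+|D|)$ to $\sum_Q\sum_k32^{-(j+k)}|\Gamma_k(Q)|$. The edges contribute at most
\[
G=\sum_e\sum_{k\ge1}32^{-(j+k)}\,\one[e\in\Pi_{j+k}]\,\big(x(D)_e+2r_k(e)\big).
\]
The terms for different $e$ are independent and lie in $[0,1]$. By (F1), $\sum_er_k(e)\le K2^k|D|$, so $\Ex G\le\|x(D)\|_1/K+2|D|$. Lemma~\ref{lem:tail}(a) gives
\begin{equation}\label{eq:G}
\Ex e^G\le\exp\big(2\|x(D)\|_1/K+4|D|\big).
\end{equation}

Apply Markov's inequality to the products of~\eqref{eq:Y} and of~\eqref{eq:G} over the $\tau$ views, and use $|D|\le\cost(D)$. Both bounds of the claim hold except with probability $2e^{-\tau\cost(D)}$. At each gate $\sum_a\pi(a)^\tau\le1$, so
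\[
\sum_{D\ne\emptyset}e^{-\tau\cost(D)}\le(1+e^{-\tau})^{37n}-1.
\]
There are $n^{O(1)}$ frames and values of $j$, so a large $C_0$ suffices.
\end{proof}

\subsection{Decomposing a Cut}

For a $j$-program $D$ with $j\ge1$, let $D^-$ be the $(j-1)$-program obtained by dropping the last coordinate. Every visible link of $D^-$ is a visible link of $D$, so the clusters of $D^-$ refine those of $D$. For $j=0$, take $D^-$ to be empty. The \emph{piece} of a connected program $Q$ is the vector
\[
v_Q=x(Q)-\sum_{Q'\text{ cluster of }Q^-}x(Q').
\]

\begin{lemma}\label{lem:decomp}
Assume the event of Claim~\ref{cl:conc}. Let a partition of the ground set of a frame have price $\psi$, and let $c$ be the set of covered edges it cuts. In each view of the frame, $\one_c$ is a sum of pieces $v_Q$ and a remainder of $\ell_1$-norm at most $2|c|/\sqrt K$. These pieces satisfy
\[
\avg\sum_Q\|v_Q\|_2\sqrt{\lambda(Q)}=O\big(\sqrt K\,\psi+|c|/\sqrt K\big).
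\]
\end{lemma}
\begin{proof}
Give each part $j^*+1$ independent random bits. Let $c_j\subseteq c$ be the edges cut by the first $j+1$ bits. Then $\Ex|c\setminus c_j|\le2^{-j-1}|c|$, so we can fix the bits with $\sum_j2^{j/2}|c\setminus c_j|\le2|c|$. Realize each bit by a program of cost at most $\psi$, all on the same gates. The first $j+1$ of these form a $j$-program $D_j$ with
\[
x(D_j)=\one_{c_j},\qquad b(D_j)\le\psi,\qquad\cost(D_j)\le(j+1)\psi .
\]
By Claim~\ref{cl:local}, the pieces of the clusters of $D_j$ sum to $h(D_j)-h(D_{j-1})$, where $D_{-1}$ is empty. All links of $D_{j^*}$ are visible, so $h(D_{j^*})=\one_{c_{j^*}}$. Summing over $j$ gives the decomposition, with remainder $\one_{c\setminus c_{j^*}}$.

Fix $j$ and an edge $e$, and put $h=h_e(D_j)$ and $h^-=h_e(D_{j-1})$. Sums over $Q$ below are over the clusters of $D_j$. We always have $\sum_Qv_Q(e)^2\le(h+h^-)^2$. Suppose that $h,h^-\le1$. If $h^-=1$, the cluster of $D_j$ that contains the one cluster of $D_{j-1}$ cutting $e$ also cuts $e$, so every $v_Q(e)$ vanishes. If $h^-=0$, then $\sum_Qv_Q(e)^2=\one[e\in c_j\setminus c_{j-1}]$, where $c_{-1}=\emptyset$. Hence
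\[
\sum_Q\|v_Q\|_2^2\le|c\setminus c_{j-1}|+4Y(D_j)+4Y(D_{j-1}).
\]
Put $\Phi=\psi+|c|/K$. Claim~\ref{cl:conc} now gives
\[
\avg\sum_Q\|v_Q\|_2^2=O(2^{-j/2}K\Phi),\qquad\avg\sum_Q\lambda(Q)=O((j+1)^2\Phi).
\]
By Cauchy--Schwarz, the clusters of $D_j$ contribute $O((j+1)2^{-j/4}\sqrt K\,\Phi)$. Sum over $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sign}}

\paragraph{Listing the short pieces.}
Call a connected program \emph{short} if $\lambda(Q)\le\gamma\ln n$. A short program has $j\le\gamma\ln n$ and uses only gates of level at most $\gamma\ln n$. For every view and every such $j\le j^*$, draw $O(n^\gamma\log n)$ random $j$-programs on these gates, and list their short clusters. By Claim~\ref{cl:kraft}, a view has at most $n^{1+\gamma}$ short programs, and with high probability all of them are listed.

By (F1), a region of level $\ell$ has at most $2L2^\ell$ elements, each in at most $K2^\ell$ covered edges. So the regions in a sample have $\tO(mn^{2\gamma})$ incidences with edges in total. For every edge, block and coordinate, keep a count of the elements labeled $1$. The links, clusters, pieces and description lengths of a sample can then be computed in time near-linear in the number of incidences. Listing takes $\tO(p+mn^{3\gamma})$ time.

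\paragraph{Choosing the signs.}
We ignore pieces that are zero. Let $N$ be the total number of views. Each view $\omega$ keeps a vector $\sigma^\omega\in\mathbb R^E$, initially zero. A listed piece of $\omega$ is \emph{tight} once
\[
|\langle\sigma^\omega,v_Q\rangle|\ge8\|v_Q\|_2\sqrt{\lambda(Q)}.
\]
Process the edges in any order. A view is \emph{open} for $e$ if it covers $e$ and has no tight piece with $v_Q(e)\ne0$. Let $N_e$ be the number of open views. If $N_e<N/2$, set $s_e=0$. Otherwise choose $s_e=\pm1$ uniformly, and in each open view set
\[
\sigma^\omega_e=s_e\cdot\frac N{N_e}\cdot\frac{w_e}{2^{i(e)+1}}.
\]
This takes time near-linear in $Nm$ plus the total support of the listed pieces. We have $|\sigma^\omega_e|\le2$ and $\avg_\omega\sigma^\omega_e=s_ew_e/2^{i(e)+1}$. For every piece, listed or not, $\langle\sigma^\omega,v_Q\rangle$ evolves as a martingale to which Lemma~\ref{lem:tail}(b) applies.

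\paragraph{The error.}
A tight piece never changes again. So every listed piece ends with $|\langle\sigma^\omega,v_Q\rangle|\le10\|v_Q\|_2\sqrt{\lambda(Q)}$. If $\lambda(Q)>\gamma\ln n$, then for a large constant $B$,
\[
\Pr\Big[|\langle\sigma^\omega,v_Q\rangle|>B\|v_Q\|_2\sqrt{\lambda(Q)/\gamma}\Big]\le2e^{-B^2\lambda(Q)/(8\gamma)}\le2e^{-\lambda(Q)}n^{1-B^2/8}.
\]
By Claim~\ref{cl:kraft} and $N\le n^{O(1)}$, with high probability every piece of every view satisfies $|\langle\sigma^\omega,v_Q\rangle|\le B\|v_Q\|_2\sqrt{\lambda(Q)/\gamma}$.

Fix a partition $\cP$ and a non-negligible class $i$, and let $c_i=\delta(\cP)\cap E_i$. Each $\sigma^\omega$ is supported on the edges covered by its frame. Applying Lemma~\ref{lem:decomp} to each $\cP_{t,i}$ gives
\[
\Big|\sum_{e\in c_i}s_ew_e\Big|=2^{i+1}\Big|\avg_\omega\langle\sigma^\omega,\one_{c_i}\rangle\Big|
=O\Big(\frac{2^i}{\sqrt\gamma}\Big(\sqrt K\avg_t\price(\cP_{t,i})+\frac{|c_i|}{\sqrt K}\Big)\Big).
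\]
By thinness, the sum over $i$ is $O(w(\delta(\cP))/\sqrt{\gamma K})$. The negligible classes add at most $2w(\delta(\cP))/m^2$.

\paragraph{The number of deleted edges.}
A piece becomes tight with probability at most $2e^{-8\lambda(Q)}$. By (F1), its support has at most $K\sum_{a\in Q}2^{\ell(a)}\le Ke^{\lambda(Q)}$ edges. Since $\lambda(Q)\ge6$, Claim~\ref{cl:kraft} shows that the tight pieces of a view contain at most $2e^{-36}m$ edges in expectation. Each view also leaves at most $0.06m$ edges uncovered. So with probability at least $1/2$, at most $0.1mN$ pairs $(e,\omega)$ are not open. In that case at most $m/5$ edges have $s_e=0$, and one of $s$ and $-s$ has at least $2m/5$ entries equal to $-1$. Repeat the choice of signs $O(\log n)$ times and keep a successful trial. With high probability the error bound holds in all trials. \qed

\section{Handling Weights and Finding a Thin Family}\label{sec:weights}

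This section proves Theorem~\ref{thm:thin}. We build the frames one after another, moving the charges away from edges that have already been charged heavily. To need only polylogarithmically many frames, we place all charges on a small random sample.

\begin{lemma}\label{lem:sample}
In $\tO(p)$ time we can find $E^*\subseteq E$ with $|E\setminus E^*|\le m/100$ and the following property. Let $R$ contain each edge of $E^*$ independently with probability $q=\min(1,C_1L^2/K)$, where $C_1\ge1$. With high probability, $w(R\cap\delta(\cP))=O(q)\,w(\delta(\cP))$ for every partition $\cP$.
\end{lemma}
\begin{proof}
Maintain $k=\lfloor K/100\rfloor$ forests on $V$, and scan the edges by non-increasing class. Find the first forest in which $e$ meets two components, and add to it one arc inside $e$ that joins two of them. The arc inherits the class of $e$. If there is no such forest, put $e$ in $E^*$. The components of each forest refine those of the preceding one, so binary search and union-find give the running time. At most $kn\le m/100$ edges create arcs.

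Assume $q<1$, and consider a bipartition $\cP$. Let $a_i$ be the number of cut edges of class at least $i$. Some forest has $\alpha\le a_i/k$ cut arcs of class at least $i$. These arcs determine the set $S_i=\delta(\cP)\cap E^*\cap E_i$, because each edge of $E^*\cap E_i$ lies in one component of that forest's arcs of class at least $i$. If $\alpha=0$, then $S_i$ is empty. For given $i$ and $\alpha\ge1$ there are at most $kn^\alpha$ possible sets $S_i$. By Lemma~\ref{lem:tail}(a) and a union bound, all of them satisfy $|R\cap S_i|\le2q|S_i|+O(\alpha L)$. Therefore
\[
w(R\cap\delta(\cP))\le\sum_i2^{i+1}\big(2q|S_i|+O(La_i/k)\big)=O(q+L/K)\,w(\delta(\cP)),
\]
and $L/K\le q$. For a general partition, a random union of its parts cuts each edge of $\delta(\cP)$ with probability at least $1/2$ and cuts no other edge. So the bound extends with a loss of a factor $2$.
\end{proof}

\begin{lemma}\label{lem:one}
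Given $A_0\subseteq E$, in $\tO(p)$ time we can construct a frame and charges $z:A_0\to[0,z_{\max}]$ of total at most $C_2n$, where $z_{\max}=\Theta(L^5)$ and $C_2$ is a constant. All but $|A_0|/1000+21n$ edges of $A_0$ are covered. The set of covered edges belongs to a collection of $e^{O(nL^2)}$ subsets of $E$ that does not depend on $A_0$.

Moreover, for every partition $\cP$ of $V$ and each non-negligible class $i$, the ground set has a partition $\cP_i$ that cuts exactly the covered edges in $\delta(\cP)\cap E_i$, and
\[
\sum_i2^i\price(\cP_i)\le\sum_{e\in A_0\cap\delta(\cP)}w_ez(e).
\]
\end{lemma}
\begin{proof}
Scan $A_0$ by non-increasing class and grow a forest on $V$. If $e$ meets two components, add one arc inside $e$ joining two of them. This arc is owned by $e$ and has its class. Call an edge $e\in E$ \emph{spanned} if it lies in one component of the arcs of class at least $i(e)$. All edges of $A_0$ other than the fewer than $n$ owners are spanned.

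For each class $i$, form a forest $F_i$. Contract the arcs of class at least $i+L$, delete those of class below $i$, and remove isolated nodes. Let $W_0$ be the disjoint union of the node sets of the $F_i$. A spanned edge of class $i$ becomes either a single node, in which case its image is empty, or a subset of one tree of $F_i$, which is its image. Each arc has copies in at most $L$ forests, so all of this takes $\tO(p)$ time by union-find.

Give the copy in $F_i$ of an arc of class $i+x$ the length $\max(2^{-x/4},1/L)$. The copies of one arc have total length less than $8$. Root all the trees in a canonical way and walk around them one after another by canonical Euler tours. Between trees, jump from root to root, and give each jump length $1/L$. There are fewer than $nL$ trees, so the walk has length less than $17n$. Place each node at the time of its first visit. Each gap then corresponds to a portion of the walk, and each arc copy is used by at most two gaps.

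Apply Lemma~\ref{lem:line} to the images of the spanned edges. The available edges are the non-owners in $A_0$. For a non-owner put $z(e)=y(\hat e)$. For an owner put
\[
z(e)=\sum_{x=0}^{L-1}2^{-x}\sum_gy(g),
\]
where the inner sum is over the gaps that use the copy of its arc in $F_{i(e)-x}$, if there is one. Now $2^{-x}$ is at most the fourth power of the length of that copy, and the lengths used by $g$ sum to at most $|g|$. So Lemma~\ref{lem:line}(b) gives both bounds on $z$. Parts (c) and (d) give the statements about covered edges, since the forest and its classes are described by $O(nL)$ bits.

Let class $i$ be non-negligible for $\cP$. No contracted arc of $F_i$ is cut, so $\cP$ induces a partition of each tree of $F_i$. Merge the parts containing the roots of these trees, together with all of $W_0$ outside $F_i$, into one part. Extend the result as in Lemma~\ref{lem:line}(a), and call it $\cP_i$. It cuts exactly the images of the spanned edges in $\delta(\cP)\cap E_i$.

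No jump is cut by $\cP_i$. So each cut gap uses a copy in $F_i$ of an arc cut by $\cP$. The owner $e$ of that arc is in $\delta(\cP)$, and $2^i\le2^{-x}w_e$ for $x=i(e)-i$. Multiply Lemma~\ref{lem:line}(a) by $2^i$ and sum over $i$ to finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Draw $R$ as in Lemma~\ref{lem:sample}, with $C_1$ large. With high probability $|R|\le2qm$. Also, with high probability, every set in the collection of Lemma~\ref{lem:one} that omits at least $m/20$ edges of $E^*$ omits at least $qm/40$ edges of $R$. This is trivial if $q=1$. Otherwise each set fails with probability at most $e^{-qm/160}=e^{-C_1nL^2/160}$, and a union bound applies.

Build $T=\lfloor z_{\max}qK/(200C_2)\rfloor=O(L^7)$ frames by Lemma~\ref{lem:one}. Each time, let $A_0$ be the edges of $R$ whose accumulated charge is below $z_{\max}$. At most $TC_2n/z_{\max}\le qm/200$ edges of $R$ are ever excluded. Since $qK$ exceeds a large constant, each frame omits at most
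\[
qm/200+qm/500+21n<qm/40
\]
edges of $R$. It therefore covers at least $m-m/100-m/20=0.94m$ edges.

No edge accumulates more than $2z_{\max}$, so its average charge over the frames is $O(1/(qK))$. By Lemmas~\ref{lem:one} and~\ref{lem:sample},
\[
\frac1T\sum_t\sum_i2^i\price(\cP_{t,i})=O\Big(\frac{w(R\cap\delta(\cP))}{qK}\Big)=O\Big(\frac{w(\delta(\cP))}K\Big).
\]
The family is thin, and the total time is $T\cdot\tO(p)=\tO(p)$.
\end{proof}

\appendix
\section{Appendix: Proof of Lemma~\ref{lem:forest}}\label{app:forest}

Assume $\mu=|A|>0$, since otherwise the empty forest works.

\paragraph{Large edges.}
Scan the edges. If an edge meets more than $L$ components of the current forest, join $L+1$ of them by a star of $L$ arcs inside it, and set the edge aside. There are at most $N/L$ stars. Call a node \emph{special} if it now has degree at least two. A special node is the center of a star or lies in two stars, so by acyclicity there are at most $2N/L$ of them.

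Every other edge meets at most $L$ components. It will therefore own fewer than $L$ arcs, as each arc it owns joins two components that it meets. Call these edges \emph{live}. The current components are the \emph{supernodes} of stage $0$, and all of them are \emph{active}.

\paragraph{The stages.}
Put $N_t=2^{1-2^t}N$ and $\eta_t=2^{-t}/4000$. Stage $t$ starts with at most $N_t$ active supernodes, and live edges meet only active supernodes. We partition the active supernodes into balls.

Let $B_0$ be an active supernode that is in no earlier ball of this stage. Let $a_r$ count the live edges that meet $B_r$ and no earlier ball, with $a_{-1}=0$. Form $B_{r+1}$ by adding the supernodes met by these edges, joining each new one to $B_r$ by one arc. Stop at the first $r$ at which one of the following holds.
\begin{itemize}
\item $a_r\ge\mu/N_{t+1}$. The ball $B_r$ is \emph{large}.
\item Otherwise, $a_r-a_{r-1}\le\eta_t(a_{r-1}+\mu/N_t)$. The ball $B_r$ is \emph{small}, and we discard the $a_r-a_{r-1}$ edges counted by $a_r$ but not by $a_{r-1}$.
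\end{itemize}
Until we stop, $a_r+\mu/N_t$ grows by a factor $1+\eta_t$ in each step. So $r=O(\eta_t^{-1}\log(1+N_t/N_{t+1}))=O(4^t)$. Different balls count disjoint sets of edges. Hence there are at most $N_{t+1}$ large balls, and at most $2\eta_t\mu$ edges are discarded.

Every surviving edge lies inside a small ball or meets a large ball. If a surviving edge meets both a small ball and a large ball, attach the small ball by one arc, doing this once for each such small ball. The large balls with their attachments are the active supernodes of stage $t+1$. Every other small ball is a finished tree and remains an inactive supernode. The edges inside it cease to be live.

The process ends once $N_{t+1}<1$, after $O(\log\log N)$ stages of near-linear time. At most $\sum_t2\eta_t\mu\le\mu/1000$ edges are discarded. All edges that were neither discarded nor set aside lie inside a tree.

\paragraph{Subtree masses.}
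Root the trees arbitrarily. Let $\Delta_t$ be the largest number of non-special nodes on a path in a supernode of stage $t$. Then $\Delta_0\le2$ and $\Delta_{t+1}=O(4^t)\Delta_t$, so $\Delta_t=2^{O(t^2+1)}$.

For a non-special node $x$, let $t(x)$ be the first stage at which the supernode of $x$ contains the whole subtree of $x$. If $t(x)=t\ge1$, then $x$ lies on a path in its supernode of stage $t-1$, from the top node to the upper end of an arc added in stage $t-1$ or later. There are fewer than $N_{t-1}$ such arcs. So at most $N_{t-1}\Delta_{t-1}$ nodes have $t(x)=t$.

Each node lies in the subtrees of at most $\Delta_t$ nodes with $t(x)=t$. Hence $\sum_{t(x)=t}M(x)=O(\Delta_tN)$. By Cauchy--Schwarz,
\[
\sum_{x\text{ non-special}}\sqrt{M(x)}=O(N)+\sum_{t\ge1}O\big(\sqrt{N_{t-1}\Delta_{t-1}\Delta_tN}\big)=O(N),
\]
because $N_t/N$ decays doubly exponentially. The special nodes contribute at most $L\cdot2N/L=2N$. \qed

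\end{document}
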